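\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\td}{\tilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\sg}{\mathbf{g}}
\allowdisplaybreaks

\title{Optimal Quantum Stochastic Convex Optimization\\ Via Geometric Epochs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

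\begin{abstract}
We determine the quantum query complexity of stochastic convex optimization up to logarithmic factors. Suppose that a convex function on $\R^d$ is accessed through a quantum stochastic gradient oracle with second moment at most $G^2$. We minimize it to accuracy $\eps$ over a set of diameter $R$ with $\td O(\sqrt d\,GR/\eps)$ queries. No smoothness is assumed. This matches the lower bound of Sidford and Zhang for all $d\lesssim (GR/\eps)^2$, and beyond that range classical SGD is optimal. The best earlier bounds were $\td O(d\,GR/\eps)$ and $\td O(d^{5/8}(GR/\eps)^{3/2})$. We also obtain the optimal rate under quadratic growth, and for Lipschitz sample losses we show that function values can replace gradients. The algorithm is a momentum method whose epochs have geometric length, as in SCSG. It is driven by a quantum mean estimator whose error is Gaussian even when the gradients are heavy-tailed.
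\end{abstract}

\section{Introduction}\label{sec:intro}
This paper concerns the stochastic convex optimization problem
\begin{equation}\label{eq:obj}
\min_{x\in\X} f(x),
\end{equation}
where $\X\subset\R^d$ is a convex set of diameter at most $R$, and $f$ is a convex, possibly non-smooth function that is seen only through unbiased subgradient estimates with second moment at most $G^2$. Empirical and population risk minimization with Lipschitz losses are the main examples. Write $\rho=GR/\eps$, where $\eps$ is the target accuracy.

Classically, stochastic gradient descent (SGD) solves \eqref{eq:obj} with $O(\rho^2)$ queries, and this cannot be improved even for $d=1$ \cite{NY}. A quantum computer estimates scalar means quadratically faster \cite{Heinrich,Montanaro}. It estimates the mean of a vector to Euclidean error $\xi$ with $\td O(\sqrt d\,G/\xi)$ queries \cite{CHJ}. For optimization, on the other hand, there is no quantum speedup when $d$ is large enough \cite{GKNS}. Sidford and Zhang \cite{SZ} initiated the study of the dimension-dependent complexity of \eqref{eq:obj}. They gave two algorithms and a lower bound of $\Omega(\sqrt d\,\rho)$ for $d\lesssim\rho^2$, which match only when $d$ is essentially constant. Marsden, O'Carroll, Sidford and Zhang \cite{MOSZ} improved one of the upper bounds to $\td O(d\rho)$, by running a cutting-plane method on estimates with isotropic error.\footnote{Their bound is stated in terms of the variance of the oracle, which may be smaller than $G^2$. All comparisons here are in the second-moment model of \cite{SZ}.} Table~\ref{tab:summary} lists the best bounds known to us.

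\begin{table}[t]
\centering
\caption{Query complexity of problem \eqref{eq:obj}, with $\rho=GR/\eps$. The last column ignores logarithms.}\label{tab:summary}
\begin{tabular}{l|c|c}
\toprule
 & Queries & Improves on SGD when\\
\midrule
SGD (classical) \cite{NY} & $O(\rho^2)$ & --\\
\midrule
Sidford and Zhang \cite{SZ} & $\td O(d^{3/2}\rho)$ & $d\ll\rho^{2/3}$\\
Sidford and Zhang \cite{SZ} & $\td O(d^{5/8}\rho^{3/2})$ & $d\ll\rho^{4/5}$\\
Marsden et al.\ \cite{MOSZ} & $\td O(d\rho)$ & $d\ll\rho$\\
\textbf{This paper} & $\td O(\sqrt d\,\rho)$ & $d\ll\rho^{2}$\\
\midrule
Quantum lower bound \cite{SZ} & $\Omega(\sqrt d\,\rho\wedge\rho^2)$ & --\\
\bottomrule
\end{tabular}
\end{table}

The lower bound is the cost of estimating \emph{one} gradient to error $\eps/R$. A general non-smooth objective, however, calls for many adaptively chosen gradients. The gap in the table therefore amounts to the following question. Is there a quantum algorithm that
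\begin{itemize}
\item solves all of \eqref{eq:obj} for nearly the price of one accurate gradient estimate,
\item and so beats SGD in every dimension where the lower bound permits it?
\end{itemize}

We construct such an algorithm. It follows that the quantum query complexity of \eqref{eq:obj} is
\[
\td\Theta\left(\frac{\sqrt d\,GR}{\eps}\wedge\frac{G^2R^2}{\eps^2}\right).
\]

Our starting point is the analysis of the stochastically controlled stochastic gradient (SCSG) method \cite{LJ} by Lei, Ju, Chen and Jordan \cite{LJCJ}. In SCSG an estimation error is made once and then persists through a whole epoch, so it becomes correlated with the iterates. Their idea is to give the epoch a geometric length. One-step inequalities then turn into inequalities about the last iterate, and a primal inequality (for function values) can be played against a dual one (for distances).

Persistent errors suit quantum mean estimation well. Estimating a sum of $2^j$ gradients to a fixed absolute error has quantum cost proportional to $2^j$, against $4^j$ classically. If we estimate the sum over every dyadic block of iterations to the same absolute error, then every dyadic scale has the same total cost. We use these estimates as the velocity of a momentum method. The error of an estimate then persists for as long as its block.

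The difficulty is that there are polynomially many errors, and bounding their effects one by one loses a polynomial factor. We avoid this with two further ingredients. First, we give a quantum estimator whose error is an isotropic Gaussian of prescribed variance, up to negligible total variation distance. Second, we show that with such errors each new estimate acts as a momentum refreshment in a Hamiltonian system. A refreshment cannot increase the free energy. The joint effect of all errors is thus paid for by the growth of the entropy of the iterate, which is only $\td O(d)$.

Several of the tools have a history. Dyadic aggregation comes from private counting \cite{DNPR,CSS}. It has been used for private optimization \cite{Kairouz}, and together with acceleration for smooth losses \cite{CGT}. Refreshment at memoryless times defines randomized Hamiltonian Monte Carlo \cite{BS}, which has been applied to optimization \cite{FW} and analyzed through entropy \cite{MW,MSWW}. Our estimator builds on Fourier-based gradient and mean estimation \cite{Jordan,GAW,CHJ}, on Gaussian initial states \cite{CGW}, on the splitting of a random variable by magnitude \cite{Heinrich,Montanaro,CHJ}, and on rejection sampling with a Poisson number of unbiased estimates \cite{BR,CCDR}. The observation that the shape of the quantum estimation error matters for optimization is due to \cite{MOSZ}.

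Section~\ref{sec:notation} sets up the model and states the algorithm. Section~\ref{sec:ana} states the guarantees, and Section~\ref{sec:disc} discusses their limits. The proofs are in the appendices.

\section{Notation, Assumptions and Algorithm}\label{sec:notation}
Norms are Euclidean, $a\wedge b$ is the minimum of $a$ and $b$, and $\Pi$ is the projection onto $\X$. Logarithms are natural unless a base is shown. The notation $\td O$ hides powers of logarithms of $d$ and of the relative accuracy. We write $\Ent$ for differential entropy, $\KL$ for relative entropy, and $\|X\|_{L^2}=(\E\|X\|^2)^{1/2}$. Two laws are \emph{$\delta$-close} if their total variation distance is at most $\delta$. The letters $c$ and $C$ denote positive universal constants.

A \emph{quantum sampler} for a finitely supported random vector $X$ is a unitary that maps
\[
\ket{0}\ \longmapsto\ \sum_v\sqrt{P(X=v)}\,\ket{v}\ket{\mathrm{garbage}_v},
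\]
where the garbage states are arbitrary unit vectors. A \emph{query} is one use of the unitary, of its inverse, or of a controlled version of either. As is usual in this model, real numbers are handled exactly and operations other than queries are free. We use the oracle of \cite{SZ}.

\begin{enumerate}[\textbf{A}1]
\item The function $f:\R^d\to\R$ is convex, and $\X$ is a known non-empty closed convex set of diameter at most $R$. Controlled on a register holding $x\in\R^d$, the oracle acts as a quantum sampler for a vector $\sg_f(x)$, whose law depends measurably on $x$, with
\[\E\,\sg_f(x)\in\partial f(x),\qquad \E\|\sg_f(x)\|^2\le G^2.\]
\end{enumerate}
Taking $\X$ to be a ball covers unconstrained problems with a minimizer of bounded norm. Let $x^*$ minimize $f$ over $\X$ and put $f^*=f(x^*)$. A random point $x\in\X$ is \emph{$\eps$-accurate} if $\E f(x)-f^*\le\eps$. We always assume $0<\eps\le GR/4$.

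One of our results also uses quadratic growth, which follows from strong convexity on $\X$.
\begin{enumerate}[\textbf{A}1]
\setcounter{enumi}{1}
\item There is a known $\lambda>0$ such that $f(x)-f^*\ge\frac\lambda2\|x-x^*\|^2$ for all $x\in\X$.
\end{enumerate}

Assumption \textbf{A}1 implies that $f$ is $G$-Lipschitz. We remove the constraint by setting
\[
\Phi(x)=f(x)+G\|x-\Pi x\|,\qquad L=2G.
\]
The function $\Phi$ is convex and $L$-Lipschitz, and $\Phi(x)\ge f(\Pi x)\ge f^*=\Phi(x^*)$ for all $x$. Let $\sg(x)$ be $\sg_f(x)$ plus $G(x-\Pi x)/\|x-\Pi x\|$, where the added term is zero on $\X$. Then
\[
g(x):=\E\,\sg(x)\in\partial\Phi(x),\qquad \E\|\sg(x)\|^2\le L^2.
\]

For $m\ge1$, we write $N\sim\mathrm{Geom}_m$ for the geometric law with mean $m$:
\[
\pi_t:=P(N=t)=\frac1{m+1}\left(\frac m{m+1}\right)^t,\qquad t=0,1,\ldots
\]

\subsection{Mean estimation with Gaussian error}
All queries are made inside the following subroutine.

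\begin{theorem}\label{thm:gauss}
Let $\varsigma>0$ and $\delta\in(0,1/2)$. Suppose we have a quantum sampler for $X\in\R^d$ and know that $\E\|X\|^2\le s^2$. There is a quantum algorithm $\textsc{Gauss}(X,s,\varsigma,\delta)$ whose output is $\delta$-close to $\Nor(\E X,\varsigma^2I)$ and whose expected number of queries is
\[
O\left(\frac s\varsigma\,\log^4\frac{2+s/\varsigma}{\delta}\right).
\]
\end{theorem}

Appendix~\ref{app:gauss} gives the proof. Two features of the bound are needed later. It is polylogarithmic in $1/\delta$, although $X$ has only two bounded moments. It also has no additive term, so a call with $s\ll\varsigma$ usually makes no query at all.

\subsection{Generic form of the method}
Algorithm~\ref{algo} runs $S$ stages of $K$ epochs each. Within an epoch the velocity is the sum of $K+1$ registers. For $j<K$, register $y_j$ is rewritten every $2^j$ steps. It holds either pure noise or a noisy multiple of the sum of $2^j$ consecutive past gradients.

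\begin{algorithm}[ht]
\caption{Dyadic momentum with geometric epochs}\label{algo}
\textbf{Inputs:} $x^{(0)}\in\X$, integers $S,K,m\ge1$ with $2^K>2Km$, stepsize $\eta$, tolerance $\delta$.

\textbf{Set:} $h=\eta/m$, \ $\sigma=L\sqrt{m/d}$, \ $c_j=2-(j+1)/K$.
\begin{algorithmic}[1]
\For{$i=1,\ldots,S$}
\State Draw independent $N_1,\ldots,N_K\sim\mathrm{Geom}_m$, and redraw them all until $\sum_kN_k\le2Km$;
\State Draw $\td x_0\sim\Nor(x^{(i-1)},h^2\sigma^2I)$;
\For{$k=1,\ldots,K$}
\State $x_0\gets\td x_{k-1}$; draw $y_0,\ldots,y_{K-1}\sim\Nor(0,\sigma^2I/K)$ and $y_K\sim\Nor(0,\sigma^2I)$;
\For{$t=1,\ldots,N_k$}
\State $x_t\gets x_{t-1}+h(y_0+\cdots+y_K)$;
\State $j\gets$ the largest integer such that $2^j$ divides $t$;
\State Redraw $y_0,\ldots,y_{j-1}\sim\Nor(0,\sigma^2I/K)$;
\State Let $X=-c_j2^j\sg(x_\tau)$, with $\tau$ uniform on $\{t-2^j+1,\ldots,t\}$;
\State $y_j\gets\textsc{Gauss}(X,\,2^{j+1}L,\,\sigma/\sqrt K,\,\delta)$;
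\EndFor
\State $\td x_k\gets x_{N_k}$;
\EndFor
\State $x^{(i)}\gets\Pi\big(\frac1K\sum_{k=1}^K\td x_k\big)$;
\EndFor
\end{algorithmic}
\textbf{Output:} $x^{(S)}$.
\end{algorithm}

The iterates are stored classically. A quantum sampler for $X$ prepares the uniform superposition over $\tau$, loads $x_\tau$, calls the oracle once and computes $X$. We have
\[
\E X=-c_j\sum_{s=t-2^j+1}^{t}g(x_s),\qquad \E\|X\|^2\le(2^{j+1}L)^2 .
\]

\subsection{Parameter settings}
Throughout we take
\begin{equation}\label{eq:params}
\eta=\frac{\eps}{480L^2},\qquad K=\max\{208,\lceil4\log m\rceil\},\qquad S=\lceil\log_4(3\rho)\rceil,\qquad\delta=\frac1{6KmS\rho}.
\end{equation}
This choice of $K$ gives $m\le e^{K/4}\le 2^{K/2}$ and $19K<2^{K/2}$. Therefore
\begin{equation}\label{eq:K}
2^K>2Km\qquad\text{and}\qquad\log(19Km^2)\le K.
\end{equation}
The two versions in Table~\ref{tab:setup} differ only in the mean epoch length.

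\begin{table}[ht]
\centering
\caption{The two choices of $m$ and the resulting complexities.}\label{tab:setup}
\begin{tabular}{c|c|c|c}
\toprule
 & $m$ & Assumptions & Expected queries\\
\midrule
Version 1 & $\lceil R^2/(\eta\eps)\rceil$ & \textbf{A}1 & $\td O(\sqrt d\,GR/\eps)$\\
Version 2 & $\lceil 1/(\eta\lambda)\rceil$ & \textbf{A}1, \textbf{A}2 & $\td O(\sqrt d\,G/\sqrt{\lambda\eps})$\\
\bottomrule
\end{tabular}
\end{table}

\section{Convergence Analysis}\label{sec:ana}

\subsection{One-epoch analysis}\label{sec:epoch}
We analyze an epoch in different variables. Let $w_0=\cdots=w_{K-1}=1/K$ and $w_K=1$, so that $\sum_jw_j=2$. Let $\Gamma_j=\Nor(0,\sigma^2I/w_j)$ and $\Gamma=\Gamma_0\otimes\cdots\otimes\Gamma_K$.

An \emph{ideal epoch} starts from a random point $x_0$ and independent momenta $p_0=(p_{0,0},\ldots,p_{K,0})\sim\Gamma$. Put $V_t=\sum_jw_jp_{j,t}$. For every $t\ge1$, let
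\begin{equation}\label{eq:ideal}
x_t=x_{t-1}+hV_{t-1},\qquad
p_{j,t}=\begin{cases}\text{a fresh draw from }\Gamma_j&\text{if $j<K$ and $2^j$ divides $t$},\\ p_{j,t-1}-g(x_t)&\text{otherwise}.\end{cases}
\end{equation}
The epoch returns $x_N$, where $N\sim\mathrm{Geom}_m$ is independent of everything else.

This process uses the exact subgradients $g(x_t)$, which the algorithm never learns. Nevertheless, Lemma~\ref{lem:equiv} shows that if \textsc{Gauss} is exact, then the points $x_t$ with $t<2^K$ have the same joint law here as in Algorithm~\ref{algo}. For a random point $x$, define
\[
\Delta(x)=\E\Phi(x)-f^*,\qquad D(x)=\E\|x-x^*\|^2 .
\]

\begin{theorem}\label{thm:epoch}
Assume \textbf{A}1, and let $x_0$ have finite second moment and finite entropy. Then the output $x_N$ of an ideal epoch has the same two properties, and
\begin{align*}
\Delta(x_N)\le{}&\Big(12+\frac1m\Big)\big(\Delta(x_0)-\Delta(x_N)\big)+\frac{D(x_0)-D(x_N)}{2\eta m}\\
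&+\frac{12\eta L^2}{d}\big(\Ent(x_N)-\Ent(x_0)\big)+17\eta L^2 .
\end{align*}
\end{theorem}

See Appendix~\ref{app:epoch} for the proof. All three differences on the right telescope over consecutive epochs.

\subsection{Convergence analysis for convex objectives}
The entropy grows by at most $dK$ during a stage. As a result, a stage satisfies nearly the same bound as $Km$ steps of SGD with stepsize $\eta$.

\begin{theorem}\label{thm:stage}
Assume \textbf{A}1, let $K$ be as in \eqref{eq:params}, and suppose that \textsc{Gauss} is exact. Then
\[
\E\big[f(x^{(i)})-f^*\,\big|\,x^{(i-1)}\big]\le\frac{f(x^{(i-1)})-f^*}{8}+\frac{\|x^{(i-1)}-x^*\|^2}{\eta mK}+60\eta L^2 .
\]
\end{theorem}

By Theorem~\ref{thm:gauss}, the expected cost of a stage is only $\td O(\sqrt{dm})$ queries. This gives the main result.

\begin{corollary}[Main result]\label{cor:main}
Under \textbf{A}1, Version 1 of Algorithm~\ref{algo} returns an $\eps$-accurate point. Its expected number of queries is
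\[
O\left(\frac{\sqrt d\,GR}{\eps}\,\log^8\frac{dGR}{\eps}\right).
\]
\end{corollary}

By Markov's inequality, the same bound holds in the worst case if one asks for error $\eps$ with probability $2/3$. For $d\ge\rho^2$ one runs SGD instead. Together these match the following lower bound, which is due to \cite{SZ} and rests on \cite{CHJ}. We include a short proof so that both bounds are established in the same model.

\begin{proposition}\label{prop:lower}
Let $\rho\ge4$. A quantum algorithm that is $\eps$-accurate on all instances satisfying \textbf{A}1 makes $\Omega(\sqrt d\,\rho\wedge\rho^2)$ queries in expectation on some instance.
\end{proposition}

When the stochastic gradients are bounded, the algorithm needs only their inner products with random directions. These can be computed from function values.

\begin{corollary}[Function values]\label{cor:values}
Let $f(x)=\E F(x;\xi)$, where each $F(\cdot;\xi)$ is convex and $G$-Lipschitz on $\R^d$, and let $\X$ be as in \textbf{A}1. Suppose that in place of the gradient oracle we have a quantum sampler for $\xi$ and a unitary that evaluates $F(x;\xi)$. Then an $\eps$-accurate point can be found with $\td O(\sqrt d\,\rho)$ uses of these two oracles in expectation.
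\end{corollary}

For comparison, the classical complexity with two evaluations per sample is of order $d\rho^2$ \cite{DJWW}. The results of this subsection are proved in Appendices~\ref{app:conv} and~\ref{app:lower}.

\subsection{Convergence analysis under quadratic growth}
Under \textbf{A}2 the distance term in Theorem~\ref{thm:stage} is bounded by a multiple of the current gap, so it is absorbed into the contraction.

\begin{corollary}\label{cor:growth}
Assume \textbf{A}1 and \textbf{A}2, and let $\rho_\lambda=G/\sqrt{\lambda\eps}\ge16$. Version 2 of Algorithm~\ref{algo} returns an $\eps$-accurate point with $\td O(\sqrt d\,\rho_\lambda)$ queries in expectation. Conversely, for given $G$, $\lambda$ and $\eps$, there are such problems that require $\Omega(\sqrt d\,\rho_\lambda\wedge\rho_\lambda^2)$ queries.
\end{corollary}

\section{Discussion}\label{sec:disc}
Up to logarithmic factors, minimizing a convex function with a quantum stochastic gradient oracle takes no more queries than estimating one gradient. A polynomial quantum speedup exists exactly when $d$ is polynomially smaller than $(GR/\eps)^2$.

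Our bounds count queries only. Algorithm~\ref{algo} still performs $\td O(\rho^2)$ classical vector updates, most of them without a query when $d\ll\rho^2$, and it loads stored iterates in superposition. We therefore claim no gain in running time when queries are cheap. Like the earlier algorithms, it may query points outside $\X$. We have not optimized the logarithms or the constants.

Two questions remain. The first is the optimal rate when the variance of the oracle is much smaller than $G^2$, where the bound of \cite{MOSZ} can be better than ours. The second is the case of non-Euclidean norms, since our argument uses a quadratic kinetic energy.

\newpage
\appendix

\section{Technical Lemmas}\label{app:lemmas}
The first lemma is the identity for geometric stopping from \cite[Lemma A.2]{LJCJ}.

\begin{lemma}\label{lem:geom}
Let $N\sim\mathrm{Geom}_m$. Then $\sum_{t>s}\pi_t=m\pi_s$ for all $s\ge0$. Every real sequence $(a_t)$ of at most polynomial growth satisfies
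\[
\E a_N-a_0=m\,\E(a_{N+1}-a_N).
\]
Moreover, $\E N^4\le75m^4$.
\end{lemma}
\begin{proof}
We have $\sum_{t>s}\pi_t=(m/(m+1))^{s+1}=m\pi_s$. Hence
\[
\E a_N-a_0=\sum_s(a_{s+1}-a_s)P(N>s)=m\sum_s\pi_s(a_{s+1}-a_s).
\]
The $k$-th factorial moment of $N$ is $k!\,m^k$, so $\E N^4=24m^4+36m^3+14m^2+m$.
\end{proof}

The second lemma bounds weighted sums of momenta by a relative entropy.

\begin{lemma}\label{lem:DV}
Let $p=(p_0,\ldots,p_K)$ be random, and let $U=\sum_ja_jw_jp_j$ with fixed $a_j\in[0,1]$. Then
\[
\E\|U\|^2\le8\sigma^2\,\KL(\mathrm{Law}(p)\,\|\,\Gamma)+3\sigma^2d .
\]
\end{lemma}
\begin{proof}
Under $\Gamma$ we have $U\sim\Nor(0,vI)$ with $v=\sigma^2\sum_ja_j^2w_j\le2\sigma^2$. Thus
\[
\E_\Gamma\exp\big(\|U\|^2/(8\sigma^2)\big)=\big(1-v/(4\sigma^2)\big)^{-d/2}\le2^{d/2}.
\]
Apply the Donsker--Varadhan inequality $\E\psi(p)\le\KL(\mathrm{Law}(p)\|\Gamma)+\log\E_\Gamma e^{\psi}$ to $\psi=\|U\|^2/(8\sigma^2)$, and use $4\log2<3$.
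\end{proof}

We use two published results about quantum circuits. The first converts a probability into a phase \cite{GAW}. In the form below it is the block-Hamiltonian simulation theorem of \cite{GSLW}, applied to $\mathcal W^\dagger Z\mathcal W$. Here $Z$ acts on the flag qubit, so this unitary block-encodes $\mathrm{diag}(1-2q(u))$.

\begin{lemma}[\cite{GAW,GSLW}]\label{lem:phase}
Suppose that a unitary $\mathcal W$ maps
\[
\ket u\ket0\mapsto\ket u\big(\sqrt{q(u)}\,\ket1\ket{\psi_{u}}+\sqrt{1-q(u)}\,\ket0\ket{\psi'_{u}}\big)
\]
for all $u$ in a finite set, where $\psi_u$ and $\psi_u'$ are unit vectors. For $T\ge1$ and $\delta\in(0,1/2)$, the map $\ket u\ket0\mapsto e^{iTq(u)}\ket u\ket0$ can be implemented to error $\delta$ in operator norm with $O(T\log(1/\delta))$ queries to $\mathcal W$.
\end{lemma}

The second is the rank-one case of uniform singular value amplification.

\begin{lemma}[\cite{GSLW}]\label{lem:amp}
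Let $A\ge2$ and $\delta\in(0,1/2)$. Suppose that $\mathcal W\ket0=a\ket1\ket\psi+\sqrt{1-a^2}\,\ket0\ket{\psi'}$ for unit vectors $\psi,\psi'$ and an unknown $a\in[0,1/(2A)]$. With $O(A\log(A/\delta))$ queries to $\mathcal W$ one can implement a unitary that prepares
\[
\td a\,\ket1\ket\psi\ket0+\sqrt{1-\td a^2}\,\ket0\ket{\psi''},\qquad\text{where }|\td a-Aa|\le\delta Aa .
\]
\end{lemma}

The last lemma describes the Fourier transform of a discretized Gaussian state. For odd $M$, let $\alpha=\sqrt{2\pi/M}$ and $\mathcal G=\{\alpha k:k\in\mathbb Z,\ |k|<M/2\}$. Let $\nu$ be the law on $\mathcal G$ with $\nu(u)\propto e^{-2u^2}$. The Fourier transform on $\mathcal G$ is the unitary $\ket u\mapsto M^{-1/2}\sum_{y\in\mathcal G}e^{-iuy}\ket y$.

\begin{lemma}\label{lem:grid}
Let $\mu\in\R$ with $|\mu|\le M\alpha/4$. Apply the Fourier transform to $\sum_{u}\sqrt{\nu(u)}\,e^{iu\mu}\ket u$, measure, and add an independent uniform variable on $[-\alpha/2,\alpha/2]$. The result is $O(M^{-1/2})$-close to $\Nor(\mu,1)$.
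\end{lemma}
\begin{proof}
Let $a(u)=(2/\pi)^{1/4}e^{-u^2}$ and $b(y)=(2\pi)^{-1/4}e^{-y^2/4}$. Then $b$ is the unitary Fourier transform of $a$ on $\R$, and $b^2$ is the standard normal density. Since $2\pi/\alpha=M\alpha$, Poisson summation gives
\[
M^{-1/2}\sum_{u\in\alpha\mathbb Z}\sqrt\alpha\,a(u)e^{iu(\mu-y)}=\sqrt\alpha\sum_{n\in\mathbb Z}b(y-\mu+nM\alpha).
\]
Fix $y\in\mathcal G$ and note that $(M\alpha)^2=2\pi M$. On the left, the terms with $u\notin\mathcal G$ have $|u|>M\alpha/2$. On the right, the terms with $n\ne0$ have $|y-\mu+nM\alpha|\ge|n|M\alpha/4$. Each of these two groups sums to $O(e^{-cM})$. Poisson summation also gives $\alpha\sum_{u\in\mathcal G}a(u)^2=1+O(e^{-cM})$.

Hence $y$ is measured with probability $\alpha\,b(y-\mu)^2+O(e^{-cM})$. Up to an $L^1$ error of $O(Me^{-cM})$, the output density therefore equals $b(y-\mu)^2$ on the cell of width $\alpha$ around each $y\in\mathcal G$. On the union of the cells, this step function is within $\alpha\int|(b^2)'|=O(\alpha)$ of the density of $\Nor(\mu,1)$ in $L^1$. The mass of $\Nor(\mu,1)$ outside the cells is $O(e^{-cM})$.
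\end{proof}

\section{Mean Estimation with Gaussian Error}\label{app:gauss}
We first treat bounded vectors.

\begin{lemma}\label{lem:bounded}
Suppose we have a quantum sampler for $X\in\R^d$ with $\|X\|\le\beta$, and let $\mu=\E X$. For every $\beta>0$ and $\delta\in(0,1/2)$, one can produce a vector that is $\delta$-close to $\Nor(\mu,I)$ with $O\big(\beta\log^{3/2}((2+\beta)/\delta)\big)$ queries in expectation.
\end{lemma}
\begin{proof}
Take $M$ odd and so large that three conditions hold: $M\alpha/4\ge\beta$, the error in Lemma~\ref{lem:grid} is at most $\delta/(4d)$, and $\E_\nu e^{u^2}\le2$. The last is possible because this expectation tends to $\sqrt2$ as $M\to\infty$.

Let $u$ have law $\nu^{\otimes d}$ or $\Nor(0,I)$. In both cases its coordinates are independent, symmetric and sub-Gaussian with a universal constant. So $P(|\la u,v\ra|>t\beta)\le2e^{-ct^2}$ for every fixed $v$ with $\|v\|\le\beta$. Put
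\[
\Lambda=C\sqrt{\log((2+\beta)/\delta)}\ge1,\qquad T=\beta\Lambda,\qquad \varphi(u)=\E_X\clip(\la u,X\ra),
\]
where $\clip$ is the projection onto $[-T,T]$. Integrating the tail bound gives $\E(|\la u,X\ra|-T)_+=O(\beta e^{-c\Lambda^2})$. For large $C$ this is at most $\delta^2/200$. Hence, under both laws of $u$ and with a factor of two to spare,
\begin{equation}\label{eq:phi}
\E_u|\varphi(u)-\la u,\mu\ra|\le\delta^2/100 .
\end{equation}
Let $q(u)=(T+\varphi(u))/(2T)\in[0,1]$. There are two cases.

\begin{enumerate}
\item Suppose $T\ge1$. Query the sampler once, and rotate a flag qubit so that it equals $1$ with probability $(T+\clip\la u,X\ra)/(2T)$ given $(u,X)$. This is a unitary $\mathcal W$ as in Lemma~\ref{lem:phase}. So with $O(T\log(1/\delta))$ queries we can apply the phase $e^{2iTq(u)}=e^{iT}e^{i\varphi(u)}$ to error $\delta/4$.

Apply this phase to $\sum_u\sqrt{\nu^{\otimes d}(u)}\,\ket u$. We have $|e^{ia}-e^{ib}|^2\le2|a-b|$ for real $a,b$. By \eqref{eq:phi}, the resulting state is therefore, up to a global phase, within $\delta/4+\sqrt2\,\delta/10$ of
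\[
\sum_u\sqrt{\nu^{\otimes d}(u)}\,e^{i\la u,\mu\ra}\ket u .
\]
This is a product state. Apply the procedure of Lemma~\ref{lem:grid} to each coordinate. The total error is at most $\delta/4+\sqrt2\,\delta/10+\delta/4<\delta$.

\item Suppose $T<1$. Draw $u\sim\Nor(0,I)$ and $n\sim\mathrm{Poisson}(2T)$. Obtain independent copies $X_1,\ldots,X_n$ by measuring the sampler. Accept $u$ with probability $\prod_{l\le n}(T+\clip\la u,X_l\ra)/(2T)$, and otherwise start again.

Given $u$, the acceptance probability is $\E\,q(u)^n=e^{\varphi(u)-T}\ge e^{-2}$. The expected number of queries is thus at most $2e^2T$. Relative to $\Nor(0,I)$, the output has density proportional to $e^{\varphi(u)}$, and $\Nor(\mu,I)$ has density proportional to $e^{\la u,\mu\ra}$. Use $|e^a-e^b|\le(e^a+e^b)(1\wedge|a-b|)$, the Cauchy--Schwarz inequality, \eqref{eq:phi} and $\|\mu\|<1$ to obtain
\[
\E_u\big|e^{\varphi(u)}-e^{\la u,\mu\ra}\big|\le\big(e+e^{\|\mu\|^2}\big)\frac\delta{10}<\delta .
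\]
The total variation distance is at most this quantity divided by $\E_u e^{\la u,\mu\ra}\ge1$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
By rescaling we may take $\varsigma=1$. Let $\ell=\log((2+s)/\delta)$, $J=\lceil\ell/\log2\rceil$ and $\delta'=\delta/(6(2+s))$. Define the events
\[
E_0=\{\|X\|\le4s\},\qquad E_k=\{2^{k+1}s<\|X\|\le2^{k+2}s\}\quad(1\le k<J).
\]
Let $X_0=X\mathbf 1_{E_0}$. For $k\ge1$, Markov's inequality gives $\sqrt{P(E_k)}\le2^{-k-1}$. Flag the event $E_k$ and apply Lemma~\ref{lem:amp} with $A=2^k$ and accuracy $\delta'$. Let $X_k$ be $4^{-k}$ times the sampled vector if the new flag equals $1$, and zero otherwise. Given that the flag equals $1$, the sampled vector still has the law of $X$ given $E_k$. So for all $0\le k<J$,
\[
\|X_k\|\le\frac{4s}{2^k},\qquad\E X_k=\vartheta_k\,\E[X\mathbf 1_{E_k}],\qquad|\vartheta_k-1|\le3\delta' .
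\]
We have a quantum sampler for $X_k$ that costs $O(2^k\ell)$ queries. Moreover,
\begin{equation}\label{eq:bias}
\Big\|\E X-\sum_{k<J}\E X_k\Big\|\le3\delta'\,\E\|X\|+\E\big[\|X\|\mathbf 1\{\|X\|>2^{J+1}s\}\big]\le3\delta's+\frac s{2^{J+1}}\le\delta .
\end{equation}

For each $k$, apply Lemma~\ref{lem:bounded} to $\sqrt J\,X_k$ with accuracy $\delta/(2J)$, and divide the result by $\sqrt J$. Output the sum of these $J$ independent vectors. It is $\delta/2$-close to $\Nor(\sum_k\E X_k,I)$. By \eqref{eq:bias} and Pinsker's inequality, that law is $\delta/2$-close to $\Nor(\E X,I)$. The expected number of queries is
\[
\sum_{k<J}O\Big(\frac{\sqrt J\,s}{2^k}\,\ell^{3/2}\Big)\cdot O(2^k\ell)=O(s\ell^4).\qedhere
\]
\end{proof}

\section{One-Epoch Analysis}\label{app:epoch}
Write $g_t=g(x_t)$. Let $r_j(t)=2^j\lfloor t/2^j\rfloor$ for $j<K$, and let $r_K(t)=0$. Thus $r_j(t)$ is the last time up to $t$ at which momentum $j$ was drawn afresh, and \eqref{eq:ideal} gives
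\begin{equation}\label{eq:V}
V_t=\sum_{j=0}^Kw_j\,p_{j,r_j(t)}-\sum_{j=0}^Kw_j\sum_{r_j(t)<s\le t}g_s .
\end{equation}
We first connect this to the algorithm.

\begin{lemma}\label{lem:equiv}
Suppose that \textsc{Gauss} is exact, and fix $n<2^K$. Given the same $x_0$, the sequence $(x_0,\ldots,x_n)$ has the same law in the inner loop of Algorithm~\ref{algo} as in \eqref{eq:ideal}.
\end{lemma}
\begin{proof}
Register $j$ is written at exactly the times $r$ at which momentum $j$ is drawn afresh. The centered Gaussian part of the written value has the same law as $w_jp_{j,r}$ and is independent of the past. Couple the two processes so that these vectors are equal. Suppose that the positions agree up to time $t<2^K$. We show that the velocities after step $t$ agree.

Let $j<K$. If bit $j$ of $t$ is $1$, then $r_j(t)$ is an odd multiple of $2^j$ and $r_{j+1}(t)=r_j(t)-2^j$. In this case $y_j$ was last written by \textsc{Gauss}. If the bit is $0$, then $r_{j+1}(t)=r_j(t)$ and $y_j$ is pure noise. In both cases
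\[
y_j=w_jp_{j,r_j(t)}-c_j\sum_{r_{j+1}(t)<s\le r_j(t)}g_s .
\]
Also $y_K=w_Kp_{K,0}$. Since $c_j=\sum_{l>j}w_l$ and $r_0(t)=t$,
\[
\sum_{j<K}c_j\sum_{r_{j+1}(t)<s\le r_j(t)}g_s=\sum_{l=0}^Kw_l\sum_{j<l}\ \sum_{r_{j+1}(t)<s\le r_j(t)}g_s=\sum_{l=0}^Kw_l\sum_{r_l(t)<s\le t}g_s .
\]
By \eqref{eq:V}, $\sum_jy_j=V_t$, so the positions also agree at time $t+1$.
\end{proof}

The rest of this appendix concerns an ideal epoch in which $x_0$ has finite second moment and finite entropy. Put
\[
\Delta_t=\Delta(x_t),\qquad D_t=D(x_t),\qquad\kappa_t=\KL(\mathrm{Law}(p_t)\,\|\,\Gamma),\qquad\theta=h\sigma^2=\frac{\eta L^2}d,
\]
where $p_t=(p_{0,t},\ldots,p_{K,t})$. We start with a crude moment bound.

\begin{lemma}\label{lem:moment}
Let $r=h\sigma\sqrt d=\eta L/\sqrt m$. Then $\|x_t-x_0\|_{L^2}\le2rt^2$ for all $t$, and $\|x_N-x_0\|_{L^2}\le18rm^2$.
\end{lemma}
\begin{proof}
The first sum in \eqref{eq:V} has law $\Nor(0,2\sigma^2I)$. The second has norm at most $2tL\le2t\sigma\sqrt d$. So $h\|V_t\|_{L^2}\le2r(1+t)$, and summing over the steps gives the first bound. The second follows from $\E N^4\le75m^4$.
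\end{proof}

In particular $\Delta_t$, $D_t$ and the second moments of the momenta grow at most polynomially in $t$. Next comes the primal inequality. Its right side does not depend on the number of refreshments.

\begin{lemma}\label{lem:primal}
The entropy $\Ent(x_N)$ is finite, and
\[
\theta\,\E\kappa_N\le\Delta(x_0)-\Delta(x_N)+\theta\big(\Ent(x_N)-\Ent(x_0)\big)+\eta L^2 .
\]
\end{lemma}
\begin{proof}
The density of $\Gamma$ is $e^{-Q}$, where $Q(p)=\sum_jw_j\|p_j\|^2/(2\sigma^2)+\text{const}$. Define
\[
H_t=\E Q(p_t)-\Ent(x_t,p_t).
\]
We split step $t$ into two parts and follow the free energy $\Delta_t+\theta H_t$.

In the first part, $x$ moves by $hV_{t-1}$, and then $g_t$ is subtracted from \emph{every} momentum. The two maps have the forms $(x,p)\mapsto(x+a(p),p)$ and $(x,p)\mapsto(x,p+b(x))$ with $a$ and $b$ measurable. They are bijections, and by Fubini's theorem they preserve Lebesgue measure. So the joint entropy does not change. Since $\sum_jw_j=2$, the quantity $\theta Q$ changes by
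\[
\frac h2\sum_jw_j\big(\|p_{j,t-1}-g_t\|^2-\|p_{j,t-1}\|^2\big)=-h\la g_t,V_{t-1}\ra+h\|g_t\|^2 .
\]
By convexity, $\Phi(x_t)-\Phi(x_{t-1})\le h\la g_t,V_{t-1}\ra$. Hence the first part raises the free energy by at most $hL^2$.

In the second part, a fixed subset $p'$ of the momenta is replaced by a fresh draw from the corresponding marginal $\Gamma'$ of $\Gamma$. Let $z$ denote the remaining variables, including $x_t$. The value of $H$ falls by
\[
\big[\Ent(z)+\Ent(p')-\Ent(z,p')\big]+\KL(\mathrm{Law}(p')\,\|\,\Gamma')\ \ge\ 0 .
\]
All entropies here are finite, by induction on $t$. Indeed, finite second moments bound them from above, and subadditivity then bounds the marginal entropies from below.

We conclude that $\Delta_t+\theta H_t\le\Delta_0+\theta H_0+thL^2$. Now $H_0=-\Ent(x_0)$, and subadditivity gives $H_t\ge\kappa_t-\Ent(x_t)$. Therefore
\begin{equation}\label{eq:primal_t}
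\theta\kappa_t\le\Delta_0-\Delta_t+\theta\big(\Ent(x_t)-\Ent(x_0)\big)+thL^2 .
\end{equation}
By Lemma~\ref{lem:moment}, $\Ent(x_t)$ is bounded above by a logarithmic function of $t$. Since $\kappa_t,\Delta_t\ge0$, \eqref{eq:primal_t} shows that $\kappa_t$ and $|\Ent(x_t)|$ grow at most linearly. Average \eqref{eq:primal_t} with weights $\pi_t$, and use $h\,\E N=\eta$ and the concavity bound $\sum_t\pi_t\Ent(x_t)\le\Ent(x_N)$. This bound and Lemma~\ref{lem:moment} also show that $\Ent(x_N)$ is finite.
\end{proof}

The dual inequality bounds the suboptimality by the same quantity $\E\kappa_N$.

\begin{lemma}\label{lem:dual}
\[
\E\Delta_{N+1}\le\frac{D(x_0)-D(x_N)}{2\eta m}+12\,\theta\,\E\kappa_N+5\eta L^2 .
\]
\end{lemma}
\begin{proof}
Let $M_{j,t}=\E\la x_t-x^*,p_{j,t}\ra$. If $r_j(t)=t$, then $p_{j,t}$ is centered and independent of $x_t$, so $M_{j,t}=0$. Otherwise, by \eqref{eq:ideal} and convexity,
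\begin{align*}
M_{j,t}&=M_{j,t-1}+h\,\E\la V_{t-1},p_{j,t-1}\ra-\E\la x_t-x^*,g_t\ra\\
&\le M_{j,t-1}+h\,\E\la V_{t-1},p_{j,t-1}\ra-\Delta_t .
\end{align*}
Hence
\begin{equation}\label{eq:M}
M_{j,t}\le\sum_{r_j(t)\le s<t}\big(h\,\E\la V_s,p_{j,s}\ra-\Delta_{s+1}\big).
\end{equation}
Define numbers $a_{j,s}$ and vectors $U_s$ by
\[
m\pi_sa_{j,s}=\sum_{t>s:\ r_j(t)\le s}\pi_t,\qquad U_s=\sum_ja_{j,s}w_jp_{j,s}.
\]
Lemma~\ref{lem:geom} gives $a_{j,s}\in[0,1]$ and $a_{K,s}=1$. In particular $\sum_jw_ja_{j,s}\ge1$. Multiply \eqref{eq:M} by $w_j\pi_t$ and sum over $j$ and $t$. The sums converge absolutely. Since $\Delta_{s+1}\ge0$, we get
\begin{equation}\label{eq:cross}
\E\la x_N-x^*,V_N\ra\le mh\,\E\la V_N,U_N\ra-m\,\E\Delta_{N+1}.
\end{equation}
Let $W=8\sigma^2\E\kappa_N+3\sigma^2d$. Applying Lemma~\ref{lem:DV} at each time gives $\E\|V_N\|^2\le W$ and $\E\|U_N\|^2\le W$. So $\E\la V_N,U_N\ra\le W$ as well. Lemma~\ref{lem:geom} for the sequence $(D_t)$, together with \eqref{eq:cross}, yields
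\begin{align*}
D(x_N)-D(x_0)&=m\big(2h\,\E\la x_N-x^*,V_N\ra+h^2\,\E\|V_N\|^2\big)\\
&\le3h^2m^2W-2hm^2\,\E\Delta_{N+1}.
\end{align*}
Divide by $2hm^2=2\eta m$, and note that $\frac32hW=12\theta\,\E\kappa_N+\frac92\eta L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:epoch}]
Lemmas~\ref{lem:moment} and~\ref{lem:primal} show that $x_N$ has finite second moment and finite entropy. Lemma~\ref{lem:geom} for the sequence $(\Delta_t)$ gives
\[
\E\Delta_{N+1}=\Delta(x_N)-\frac1m\big(\Delta(x_0)-\Delta(x_N)\big).
\]
Substitute this into Lemma~\ref{lem:dual}, and bound $\theta\,\E\kappa_N$ by Lemma~\ref{lem:primal}.
\end{proof}

\section{Convergence Analysis: Upper Bounds}\label{app:conv}
\begin{proof}[Proof of Theorem~\ref{thm:stage}]
Fix $x=x^{(i-1)}\in\X$. First let $\td x_1,\ldots,\td x_K$ be the outputs of $K$ consecutive ideal epochs started from $\td x_0\sim\Nor(x,h^2\sigma^2I)$, with independent and unconditioned lengths. Summing Theorem~\ref{thm:epoch} over the epochs gives
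\begin{equation}\label{eq:sum}
\frac1K\sum_{k=1}^K\Delta(\td x_k)\le\frac{13\Delta(\td x_0)}K+\frac{D(\td x_0)}{2\eta mK}+\frac{12\eta L^2}{dK}\big(\Ent(\td x_K)-\Ent(\td x_0)\big)+17\eta L^2 .
\end{equation}
With $r$ as in Lemma~\ref{lem:moment}, we have $\|\td x_0-x\|_{L^2}=r$ and $\|\td x_K-x\|_{L^2}\le19Km^2r$. An isotropic Gaussian maximizes entropy for a given second moment. So \eqref{eq:K} gives
\[
\Ent(\td x_K)-\Ent(\td x_0)\le d\log(19Km^2)\le dK .
\]
Since $r\le\eta L$, we also have
\[
\Delta(\td x_0)\le f(x)-f^*+\eta L^2,\qquad D(\td x_0)\le\|x-x^*\|^2+\eta^2L^2 .
\]
Let $\bar x$ be the average of $\td x_1,\ldots,\td x_K$. By $f(\Pi\bar x)\le\Phi(\bar x)$, convexity and \eqref{eq:sum},
\[
\E f(\Pi\bar x)-f^*\le\frac{13(f(x)-f^*)}K+\frac{\|x-x^*\|^2}{2\eta mK}+30\eta L^2 .
\]

The event $\{\sum_kN_k\le2Km\}$ has probability at least $1/2$ by Markov's inequality. On this event every $N_k$ is less than $2^K$. By Lemma~\ref{lem:equiv}, the law of $\Pi\bar x$ given this event is the law of $x^{(i)}$. Since $f(\Pi\bar x)-f^*\ge0$, conditioning at most doubles its expectation. Finally, $26/K\le1/8$.
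\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main} and of the upper bound in Corollary~\ref{cor:growth}]
Suppose first that \textsc{Gauss} is exact, and let $F_i=\E f(x^{(i)})-f^*$. In both versions $60\eta L^2=\eps/8$. In Version 1, the middle term in Theorem~\ref{thm:stage} is at most $\eps/K$. In Version 2, \textbf{A}2 bounds it by $2(f(x^{(i-1)})-f^*)/K$. In either case
\[
F_i\le\frac{F_{i-1}}4+\frac\eps4,\qquad\text{and so}\qquad F_S\le4^{-S}GR+\frac\eps3\le\frac{2\eps}3 .
\]
The algorithm calls \textsc{Gauss} at most $2KmS$ times. Given the past, each output is $\delta$-close to the exact one. The actual run can therefore be coupled with the exact run so that they differ with probability at most $2KmS\delta=1/(3\rho)$. Since $f-f^*\le GR$ on $\X$, this adds at most $\eps/3$ to the expected error.

We now count queries. A call at level $j$ has
\[
\frac s\varsigma=\frac{2^{j+1}L\sqrt K}{\sigma}=2^{j+1}\sqrt{\frac{Kd}m}.
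\]
A stage makes at most $\sum_kN_k/2^j\le2Km/2^j$ such calls, and there are $K$ levels. By Theorem~\ref{thm:gauss}, the expected total is
\[
O\big(S\,K^{5/2}\sqrt{dm}\;\ell^4\big),\qquad\text{where }\ell=\log\frac{2+2^K\sqrt{Kd}}{\delta}=O(\log(dm\rho)).
\]
In Version 1 we have $m=O(\rho^2)$ and $K,S=O(\log\rho)$, which gives the bound of Corollary~\ref{cor:main}. In Version 2 we have $m=O(\rho_\lambda^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
Let $Z\sim\Nor(0,I)$, $a=\eps/(2G\sqrt d)$ and $f_a(x)=\E f(x+aZ)$. Then $f\le f_a\le f+\eps/2$, and $\nabla f_a$ is $(G/a)$-Lipschitz. It suffices to minimize $f_a$ to accuracy $\eps/2$.

The vector $\hat g=\nabla F(x+aZ;\xi)$ exists almost surely, has mean $\nabla f_a(x)$, and has norm at most $G$. If we use it as $\sg_f(x)$, the vector $X$ in Algorithm~\ref{algo} satisfies $\|X\|\le2^{j+1}L$. So Lemma~\ref{lem:bounded} can replace Theorem~\ref{thm:gauss}, at no greater cost. The procedure in that lemma uses $X$ only through the scalar $\la u,X\ra$. Its proof remains valid for any substitute for this scalar that preserves \eqref{eq:phi}.

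Replace $\la u,\hat g\ra$ by
\[
Y_u=\frac{F(x+aZ+bu;\xi)-F(x+aZ;\xi)}{b},\qquad b>0 .
\]
Convexity gives $Y_u\ge\la u,\hat g\ra$. Hence, uniformly in $x$,
\[
\E|Y_u-\la u,\hat g\ra|=\frac{f_a(x+bu)-f_a(x)}b-\la u,\nabla f_a(x)\ra\le\frac{bG\|u\|^2}{2a}.
\]
This bound is unaffected by adding the known penalty term and by averaging over $\tau$. The rescaling of $X$ multiplies it by a known factor. Since $\clip$ is $1$-Lipschitz and $\E\|u\|^2=O(d)$, a small enough $b$ uses at most half of the slack in \eqref{eq:phi}. The variable $Y_u$ is $(2Ga/b)$-Lipschitz in $Z$, so rounding $Z$ to a sufficiently fine finite set uses at most the other half. The resulting scalar is computed coherently from one sample of $\xi$ and two evaluations of $F$.
\end{proof}

\section{Convergence Analysis: Lower Bounds}\label{app:lower}
\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We use the adversary method \cite{Ambainis}. Let $k=d\wedge\lfloor\rho^2/16\rfloor$ and $b=4\sqrt k/\rho\le1$. Take
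\[
\X=\Big[-\frac R{2\sqrt k},\frac R{2\sqrt k}\Big]^k\times\{0\}^{d-k},\qquad f_z(x)=-\frac{Gb}k\sum_{l=1}^kz_lx_l\quad\text{for }z\in\{\pm1\}^k .
\]
The oracle picks $l$ uniformly from $\{1,\ldots,k\}$, picks a sign $\omega$ with mean $bz_l$, and returns $-G\omega e_l$. It can be implemented so that its only part depending on $z$ is a unitary $\mathcal W_z$. This unitary rotates the sign qubit by the angle $\pi/4+z_l\phi$ when the index register holds $l$, where $\phi=\frac12\arcsin b\le b$.

Consider an $\eps$-accurate algorithm that makes at most $n$ queries in expectation on each $f_z$. Let $x$ be its output and put $\chi_l=2\sqrt k\,x_l/R\in[-1,1]$. The suboptimality of $x$ is $\frac{2\eps}k\sum_l(1-z_l\chi_l)$, so $\frac1k\sum_l\E z_l\chi_l\ge1/2$. Stop the algorithm and output $0$ if it attempts more than $8n$ queries. This happens with probability at most $1/8$, so afterwards $\frac1k\sum_l\E z_l\chi_l\ge3/8$.

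Defer all measurements, and let $\psi_z$ be the state of the stopped algorithm. Let $z^l$ be $z$ with coordinate $l$ flipped. For uniformly random $z$, define
\[
\Psi=\sum_{l=1}^k\E_z\big(1-\mathrm{Re}\la\psi_z,\psi_{z^l}\ra\big).
\]
Initially $\Psi=0$, and operations that do not depend on $z$ leave it unchanged. Let $P_l$ project the index register onto $l$. The operator $\mathcal W_z^\dagger\mathcal W_{z^l}-I$ is supported on the range of $P_l$ and has norm at most $2\phi$. The same holds for inverse and controlled queries. So one query raises $\Psi$ by at most
\[
2\phi\sum_l\E_z\|P_l\psi_z\|\,\|P_l\psi_{z^l}\|\le2\phi\sum_l\E_z\|P_l\psi_z\|^2\le2b .
\]
At the end, the average of $\E z_l\chi_l$ over the pair $\{z,z^l\}$ is at most the trace distance between $\psi_z$ and $\psi_{z^l}$. That distance is at most $(2-2\,\mathrm{Re}\la\psi_z,\psi_{z^l}\ra)^{1/2}$. Jensen's inequality gives $3/8\le\sqrt{2\Psi/k}$, so $\Psi\ge k/16$. Hence $16nb\ge k/16$, that is, $n\ge\sqrt k\,\rho/1024$.
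\end{proof}

\begin{proof}[Proof of the lower bound in Corollary~\ref{cor:growth}]
Put $R=\sqrt{\eps/\lambda}$. Take the instances above with parameters $G/2$, $R$ and $2\eps$, for which the ratio $\rho$ equals $\rho_\lambda/4\ge4$. Add the known convex function that equals $\frac\lambda2\|x\|^2$ for $\|x\|\le R$ and $\lambda R\|x\|-\frac\lambda2R^2$ otherwise. Its gradient has norm at most $\lambda R\le G/2$, so the sum satisfies \textbf{A}1. The sum is $\lambda$-strongly convex on $\X$, so it satisfies \textbf{A}2. On $\X$ the added term lies in $[0,\eps/8]$. An $\eps$-accurate point for the sum is therefore $2\eps$-accurate for $f_z$, and the previous proof applies.
\end{proof}

\end{document}
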